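\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[algo2e,ruled,vlined]{algorithm2e}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\Lap}{\mathbf{Lap}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathsf{T}}

\title{Composition Saturates:\\ The Optimal Privacy Cost of Many General Computations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

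\begin{abstract}
We determine, up to factors polylogarithmic in the size of the dataset, the privacy cost of a long sequence of general private computations when each may be answered approximately. For datasets of $n$ records of $d$ bits, we give an $(\eps,\delta)$-differentially private mechanism that reproduces the output distributions of $k$ adaptively chosen $\eta$-private algorithms to within total variation distance $\tilde O\big(\eta\sqrt{nd\log k\log(1/\delta)}/\eps\big)$. We prove a matching lower bound for $k\ge 2nd$, which already holds for a fixed list of noisy Lipschitz functions. This settles the optimal error for arbitrary low-sensitivity queries under approximate differential privacy: the factor $\sqrt{d\log(1/\delta)}/\eps$ in the sample complexity of counting queries gets squared.
\end{abstract}

\section{Introduction}

An analyst who runs $k$ differentially private algorithms~\cite{DMNS06} on one dataset spends a privacy budget that grows like $\sqrt k$~\cite{DRV10}. When all outputs are reported exactly, this is tight~\cite{KOV15}. The sparse vector technique~\cite{DNRRV09,RR10,HR10} does better for threshold tests on Lipschitz functions, by paying only for positive answers. The Target-Charging Technique (TCT) of Cohen and Lyu~\cite{CL23} carries this saving over to general private algorithms. The analyst declares a \emph{prior}, a guess of the output, and pays only when the guess is wrong. Other work on general private algorithms addresses testing and selection~\cite{LT19,CHU26}.

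TCT prices an interaction by its number of wrong guesses, and leaves the guessing to the analyst. We ask what the price is when the mechanism does the guessing, and does it as well as possible. If a small error is allowed in each answer, how much privacy does an \emph{arbitrary} sequence of private computations cost?

For counting queries the answer is known. Let the dataset have $n$ records of $d$ bits, let the overall guarantee be $(\eps,\delta)$-differential privacy (DP), and put
\[
\omega=\sqrt{d\log(1/\delta)}\,/\,\eps .
\]
Private multiplicative weights~\cite{HR10} answers $k$ adaptive counting queries with additive error $O(\sqrt{\omega n\log k})$. Fingerprinting lower bounds match this when $k$ is large~\cite{BUV14,LT25}. The study of adaptive linear queries continues in~\cite{NT26}.

Beyond counting queries the answer was not known, even for the Laplace mechanism applied to arbitrary Lipschitz (low-sensitivity) functions. Boosting for queries~\cite{DRV10} handles a fixed list of such functions. The median mechanism of Roth and Roughgarden~\cite{RR10}, analyzed with advanced composition, handles adaptive ones with error $O(\omega\sqrt n\log k)$. Its dependence on $d$ is quadratically worse than that of multiplicative weights, and the same gap appears in adaptive data analysis~\cite{BNSSSU16}. For \emph{pure} DP, De~\cite{De12} showed that Lipschitz queries are harder than counting queries. For approximate DP, the best lower bounds we know of are those inherited from counting queries. This leaves a gap of $\sqrt{\omega\log k}$.

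Each of the two standard lower bound methods misses one feature of the problem. Fingerprinting hides parameters that move a little whenever one record changes. Such parameters are costly to release, but independent $d$-bit records support only about $d$ of them. Error-correcting codes let Lipschitz functions read $\Omega(nd)$ bits from the dataset. But those bits do not move when a few records change, so approximate DP can release all of them at once by a stability test~\cite{DL09}.

We construct a code that has both features, and we give a mechanism whose error matches the resulting lower bound. The optimal error for Lipschitz queries is $\tilde\Theta(\omega\sqrt{n\log k})$, and the same rate governs general private algorithms.

\section{Overview of Contributions}

A dataset is a tuple $D\in\calX^n$ with $\calX=\{0,1\}^d$. Two datasets are neighbors if they differ in one record. A function $f:\calX^n\to\R$ is \emph{Lipschitz} if it changes by at most $1$ between neighbors. The notation $\tilde O,\tilde\Omega,\tilde\Theta$ hides powers of $\log(nd)$ only. In particular it does not hide $\log k$ or $\log(1/\delta)$, which may be polynomial in $n$.

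\begin{definition}[Simulation]\label{def:sim}
A mechanism \emph{$(\alpha,\beta)$-simulates $k$ $\eta$-DP algorithms} if the following holds for every dataset $D$ and every analyst. In round $i\in[k]$ the analyst adaptively submits the description of an $\eta$-DP algorithm $\calA_i$, and the mechanism publishes a distribution $\mu_i$. With probability at least $1-\beta$, every $\mu_i$ is within total variation distance $\alpha$ of $\calA_i(D)$.
\end{definition}

The algorithms may have any output space: a test result, a set of cluster centers, or a trained model. The analyst may sample from $\mu_i$ as often as she likes. Our two main results follow.

\begin{theorem}[Upper bound]\label{thm:upper}
There is a constant $C$ such that the following holds. Let $\eps,\alpha\in(0,1]$, $\delta,\beta\in(0,1/3]$ and $k\ge3$. If
\[
\alpha\ \ge\ C\ln^2(nd/\beta)\cdot\frac{\eta\sqrt{nd\,\ln k\,\ln(1/\delta)}}{\eps},
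\]
then there is an $(\eps,\delta)$-DP mechanism that $(\alpha,\beta)$-simulates $k$ $\eta$-DP algorithms.
\end{theorem}

\begin{theorem}[Lower bound]\label{thm:lower}
There are constants $c,C>0$ such that the following holds. Let $n,d\ge2$ satisfy $\min\{n,d\}\ge C\ln^2(nd)$. Let $k\ge2nd$, $\eps\in(0,1]$ and $0<\delta\le(nd)^{-4}$. There is a fixed list of $k$ Lipschitz functions such that every $(\eps,\delta)$-DP mechanism, on some dataset and with probability greater than $1/20$, answers one of them with error greater than
\[
c\cdot\min\left\{n,\ \frac{\sqrt{nd\,\ln(k/nd)\,\ln(1/\delta)}}{\eps\,\ln(nd)}\right\}.
\]
\end{theorem}

The Laplace mechanism turns a Lipschitz function into a private algorithm, so each theorem applies to both problems (see Section~\ref{sec:cor} for the proof):

\begin{corollary}[Optimal rates]\label{cor:main}
Assume the hypotheses of Theorem~\ref{thm:lower}, and let
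\[
\Phi=\min\Big\{n,\ \sqrt{nd\,\ln k\,\ln(1/\delta)}\,/\,\eps\Big\}.
\]
There are constants $c',C'>0$ such that, for $(\eps,\delta)$-DP mechanisms with failure probability $1/20$:
\begin{enumerate}
\item The optimal worst-case error for $k$ Lipschitz queries, fixed or adaptive, lies between $c'\Phi/\ln^{3/2}(nd)$ and $C'\Phi\ln^2(nd)$.
\item Simulating $k$ $\eta$-DP algorithms to accuracy $\alpha\le1/4$ is possible if $\alpha\ge C'\eta\Phi\ln^2(nd)$, and impossible if $\alpha\le c'\eta\Phi/\ln^{3/2}(nd)$.
\end{enumerate}
\end{corollary}

In terms of sample complexity, error $\gamma n$ on many counting queries takes $\Theta(\omega\log k/\gamma^2)$ records. On Lipschitz queries it takes $\tilde\Theta(\omega^2\log k/\gamma^2)$ records. Thus the linear dependence on $d$ in the median mechanism is necessary, and so is a \emph{quadratic} dependence on $1/\eps$.\footnote{Table~1 of~\cite{BNSSSU16} lists $\tilde O(d\log k/\gamma^3)$ samples for adaptive analysis of low-sensitivity queries, via a private mechanism with $\eps\approx\gamma$. For polynomially small $\delta$, Theorem~\ref{thm:lower} shows that a private mechanism that is accurate on the dataset needs $\gamma^{-4}$ in that setting.} The median mechanism's dependence on $\log k$, on the other hand, can be improved quadratically.

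\begin{remark}[Where composition saturates]
Suppose $4Cn\ln^2(nd)\le k\le2nd$. Applying Theorem~\ref{thm:lower} to the first $\lfloor k/2n\rfloor$ bits of each record gives the lower bound $\tilde\Omega(\min\{n,\sqrt{k\log(1/\delta)}/\eps\})$. So adding independent Gaussian noise to each query remains near-optimal until $k$ reaches the bit length $nd$ of the dataset. After that the cost grows only like $\sqrt{\log k}$.
\end{remark}

\subsection{Target charging with varied weights}

Our mechanism mixes calls of very different privacy parameters. Cohen and Lyu~\cite{CL23} anticipate such an extension of TCT and leave its details to later work. We need it for their \texttt{NotPrior} targets, where a call comes with one outcome $\bot$ and is a \emph{hit} if it returns anything else. Section~\ref{sec:tct} gives a short proof, using a supermartingale as in the analysis of privacy filters~\cite{FZ21}.

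\begin{lemma}[Weighted target charging]\label{lem:tct}
Let $\eps\in(0,1]$ and $\delta\in(0,1/3]$. Consider a bounded sequence of calls. Call $i$ consists of an $\eps_i$-DP algorithm and an outcome $\bot_i$, all chosen as a function of the earlier outputs. Suppose that in every execution
\[
\max_i\eps_i\le\frac{\eps}{8\ln(1/\delta)}\qquad\text{and}\qquad\sum_{i\text{ is a hit}}\eps_i^2\le\frac{\eps^2}{24\ln(1/\delta)} .
\]
Then the sequence of outputs is $(\eps,\delta)$-DP.
\end{lemma}

\subsection{Learning the priors}

Algorithm~\ref{algo:main} follows the median mechanism~\cite{RR10} in keeping a public set $V$ of candidate datasets that shrinks over time. It answers $\calA$ by publishing the distribution of $\calA$ on a \emph{surrogate} $c\in V$.

If at least half of the candidates make $\calA$ behave nearly as it does on some $c$, the mechanism guesses that $D$ does too, and tests this guess. A miss ends the round at no charge, and a hit at least halves $V$. If there is no such $c$, then the outputs of $\calA(D)$ are informative. The mechanism pays for a few of them and discards the quarter of $V$ that explains them worst. Since $\ln|V|\le nd$, only $O(nd)$ steps are charged.

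To avoid false alarms over $k$ rounds, the usual test has a privacy parameter proportional to $\ln k$. Each hit is then charged $\ln^2k$, though it may remove only half of $V$. We instead fit the test to the tail of $V$. A test with parameter proportional to $\ell$ is used only when a hit would shrink $V$ by a factor $e^{\Omega(\ell)}$. The charge per unit of progress is therefore $O(\ln k)$. Tests with small $\ell$ are less reliable, but even their misses shrink $V$ by an $e^{-\ell}$ fraction, so there are few of them. The analysis is in Section~\ref{sec:upper}.

\begin{algorithm2e}[t]
\small
\caption{Surrogate Datasets}\label{algo:main}
\DontPrintSemicolon
\KwIn{Dataset $D\in\calX^n$. Number of rounds $k$. Accuracy parameters $\alpha,\beta$.}
$\ell_j\gets2^j\ln(20nd/\beta)$ for $j\ge0$;\quad $J\gets\min\{j\ge0:\ell_j\ge\ln k\}$\;
$\Delta\gets\alpha/(2J+2)$;\quad $s\gets\lceil8\ell_0/\alpha^2\rceil$;\quad $V\gets\calX^n$\;
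\For{$i=1,\dots,k$}{
 \textbf{Receive} an $\eta$-DP algorithm $\calA$, and write $\rho(x,y)=\TV(\calA(x),\calA(y))$\;
 \While{nothing has been published in this round}{
  \eIf{some $c\in V$ has $\rho(x,c)\le\alpha/2$ for at least half of the $x\in V$}{
   $V_h\gets\{x\in V:\rho(x,c)>\alpha/2+h\Delta\}$ for $h=0,\dots,J+1$\;
   $j\gets$ the least $h<J$ with $|V_{h+1}|>e^{-\ell_h}|V|$, or $J$ if there is none\;
   \uIf{$V_j=\emptyset$}{\textbf{Publish} the distribution $\calA(c)$\;}
   \uElseIf{$\rho(D,c)+\Lap(\Delta/(4\ell_j))\ge\alpha/2+(j+\frac12)\Delta$}{$V\gets V_j$\tcp*{level-$j$ test: hit}}
   \Else{$V\gets V\setminus V_{j+1}$\tcp*{level-$j$ test: miss}
   \textbf{Publish} the distribution $\calA(c)$\;}
  }{
   Draw $s$ independent outputs of $\calA(D)$\tcp*{sampling step}
   Remove from $V$ the $\lceil|V|/4\rceil$ datasets under which they have the lowest likelihood\;
  }
 }
}
\end{algorithm2e}

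\subsection{A code that moves with every record}

The lower bound, proved in Section~\ref{sec:lower}, rests on the following construction. Fix a random subspace of $\R^u$ of dimension $\Omega(u)$. Call $y\in\R^u$ \emph{valid} if its component orthogonal to the subspace has small entries. The position of $y$ along the subspace is unconstrained, so it carries $\Omega(u)$ free parameters, and it moves whenever one entry of $y$ is perturbed. Yet the other entries pin each entry down: two valid vectors that differ in $w\ll u$ entries are at $\ell_1$ distance $\tilde O(w)$. Hence the coordinates of the position are Lipschitz \emph{on valid vectors}, and they extend to Lipschitz functions everywhere.

We fill the dataset with many such vectors, one entry of each per record. This gives $\tilde\Omega(nd)$ parameters, each sensitive to every record. A fingerprinting argument then shows that they cannot be released with error much below $\sqrt{nd}$.

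Two further steps give the remaining factors. First, we spread each row of numbers over $t\approx\ln(1/\delta)/\eps$ records with an error-correcting code, and apply group privacy. Steinke and Ullman~\cite{SU16} use $t$ copies of each record for this purpose. Copying would divide the number of parameters by $t$, whereas a code of constant rate loses only a constant. Second, we split the dataset into about $\log k$ groups and ask for all signed sums across the groups, as in the composition of~\cite{BUV14}.

Several of these ingredients have a history. Random subspaces as codes over the reals are from~\cite{CT05}, and codes are used to build hard Lipschitz queries for pure DP in~\cite{De12}. Our correlation argument is the tracing attack of~\cite{DSSUV15}, in the form used for linear regression in~\cite{CWZ21}.

\subsection*{Conclusion}

When small errors are allowed, the cost of composing general private algorithms nearly stops growing once their number reaches the bit length of the dataset, and not before. Target charging with learned priors attains the optimal rate, and noisy Lipschitz functions are already the hardest case.

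Our mechanism takes exponential time and needs to know the output distributions of the submitted algorithms on all datasets. The two bounds differ by a polylogarithmic factor, and the lower bound assumes that $d$ is at least polylogarithmic in $n$. It would be interesting to close this gap, and to identify natural families of nonlinear queries that admit the faster rate of counting queries.

\begin{thebibliography}{99}\small
\bibitem{BNSSSU16} R.~Bassily, K.~Nissim, A.~Smith, T.~Steinke, U.~Stemmer, and J.~Ullman. Algorithmic stability for adaptive data analysis. In \emph{STOC}, 2016. arXiv:1511.02513.
\bibitem{BUV14} M.~Bun, J.~Ullman, and S.~Vadhan. Fingerprinting codes and the price of approximate differential privacy. In \emph{STOC}, 2014.
\bibitem{CWZ21} T.~T. Cai, Y.~Wang, and L.~Zhang. The cost of privacy: Optimal rates of convergence for parameter estimation with differential privacy. \emph{Annals of Statistics}, 49(5), 2021.
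\bibitem{CT05} E.~Cand\`es and T.~Tao. Decoding by linear programming. \emph{IEEE Transactions on Information Theory}, 51(12), 2005.
\bibitem{CHU26} A.~Chaturvedi, M.~Henzinger, and J.~Upadhyay. Near-optimal generalized private testing. arXiv:2605.21601, 2026.
\bibitem{CL23} E.~Cohen and X.~Lyu. The target-charging technique for privacy analysis across interactive computations. arXiv preprint, 2023.
\bibitem{De12} A.~De. Lower bounds in differential privacy. In \emph{TCC}, 2012.
\bibitem{DL09} C.~Dwork and J.~Lei. Differential privacy and robust statistics. In \emph{STOC}, 2009.
\bibitem{DMNS06} C.~Dwork, F.~McSherry, K.~Nissim, and A.~Smith. Calibrating noise to sensitivity in private data analysis. In \emph{TCC}, 2006.
\bibitem{DNRRV09} C.~Dwork, M.~Naor, O.~Reingold, G.~Rothblum, and S.~Vadhan. On the complexity of differentially private data release. In \emph{STOC}, 2009.
\bibitem{DRV10} C.~Dwork, G.~Rothblum, and S.~Vadhan. Boosting and differential privacy. In \emph{FOCS}, 2010.
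\bibitem{DSSUV15} C.~Dwork, A.~Smith, T.~Steinke, J.~Ullman, and S.~Vadhan. Robust traceability from trace amounts. In \emph{FOCS}, 2015.
\bibitem{FZ21} V.~Feldman and T.~Zrnic. Individual privacy accounting via a R\'enyi filter. In \emph{NeurIPS}, 2021.
\bibitem{HR10} M.~Hardt and G.~Rothblum. A multiplicative weights mechanism for privacy-preserving data analysis. In \emph{FOCS}, 2010.
\bibitem{KOV15} P.~Kairouz, S.~Oh, and P.~Viswanath. The composition theorem for differential privacy. In \emph{ICML}, 2015.
\bibitem{LT19} J.~Liu and K.~Talwar. Private selection from private candidates. In \emph{STOC}, 2019.
\bibitem{LT25} X.~Lyu and K.~Talwar. Fingerprinting codes meet geometry: Improved lower bounds for private query release and adaptive data analysis. arXiv:2412.14396, 2024.
\bibitem{McS34} E.~J. McShane. Extension of range of functions. \emph{Bulletin of the AMS}, 40, 1934.
\bibitem{NT26} A.~Nikolov and H.~Tang. Private online release of adaptive linear queries. arXiv:2611.05602, 2026.
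\bibitem{RR10} A.~Roth and T.~Roughgarden. Interactive privacy via the median mechanism. In \emph{STOC}, 2010.
\bibitem{SU16} T.~Steinke and J.~Ullman. Between pure and approximate differential privacy. \emph{Journal of Privacy and Confidentiality}, 7(2), 2016.
\bibitem{Ver12} R.~Vershynin. Introduction to the non-asymptotic analysis of random matrices. In \emph{Compressed Sensing: Theory and Applications}. Cambridge University Press, 2012.
\end{thebibliography}

\appendix

\section{Preliminaries}

\paragraph*{Notation.} We write $\dist(D,D')$ for the number of records in which two datasets differ. For vectors $\|\cdot\|$ is the Euclidean norm, and for matrices it is the operator norm. The Frobenius norm is $\|\cdot\|_F$, and $\langle\cdot,\cdot\rangle$ is the entrywise inner product. The $i$th row of a matrix $M$ is $M_i$.

A mechanism is $(\eps,\delta)$-DP if, for every analyst, every pair of neighbors $D,D'$ and every set $O$ of transcripts, $\Pr_D[O]\le e^\eps\Pr_{D'}[O]+\delta$. It suffices to consider deterministic analysts. We write $\eps$-DP for $(\eps,0)$-DP. Iterating the definition gives \emph{group privacy}: if $\dist(D,D')\le t$, then
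\begin{equation}\label{eq:group}
\Pr\nolimits_D[O]\le e^{t\eps}\Pr\nolimits_{D'}[O]+te^{t\eps}\delta .
\end{equation}

The distribution $\Lap(b)$ has density proportional to $e^{-|x|/b}$. Adding it to a function that changes by at most $\eta$ between neighbors is $(\eta/b)$-DP. If $\calA$ is $\eta$-DP, then $\TV(\calA(D),\calA(D'))\le(1-e^{-\eta})\le\eta$ for neighbors $D,D'$. For densities $p,q$ we use the standard inequality $\int\sqrt{pq}\le\sqrt{1-\TV(p,q)^2}$.

We also use the following two facts.

\begin{lemma}[Lipschitz extension~\cite{McS34}]\label{lem:ext}
Let $K\subseteq\calX^n$ be nonempty, and let $F:K\to\R$ satisfy $|F(x)-F(y)|\le\dist(x,y)$ on $K$. Then $f(x)=\min_{y\in K}\{F(y)+\dist(x,y)\}$ is Lipschitz on $\calX^n$ and equals $F$ on $K$.
\end{lemma}

\begin{lemma}[Random sign matrices~{\cite[Theorem 5.39]{Ver12}}]\label{lem:ver}
There are constants $c_0,C_0>0$ such that the following holds for every $\xi\ge0$. With probability at least $1-2e^{-c_0\xi^2}$, all singular values of a uniformly random matrix in $\{\pm1\}^{N\times m}$, $N\ge m$, lie within $C_0\sqrt m+\xi$ of $\sqrt N$.
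\end{lemma}

\section{Target Charging with Varied Weights}\label{sec:tct}

\begin{proof}[Proof of Lemma~\ref{lem:tct}]
Fix neighbors $D,D'$ and put $a=2\ln(1/\delta)/\eps\ge2$. Then $a\eps_i\le1/4$ and $\eps_i\le1/8$ for every call.

Condition on the outputs before call $i$. Let $P,P'$ be the distributions of its output on $D,D'$, and let $r=dP'/dP\in[e^{-\eps_i},e^{\eps_i}]$. Let $H$ be the indicator of a hit. Expectations are under $P$, and $p=\E H$. We have $\E r=1$ and $|r-1|\le\gamma:=1.07\eps_i$.

We first bound the variance of $r$. The hits contribute at most $p\gamma^2$ to $\E(r-1)^2$. If $p<1$, then $\E r=1$ gives
\[
(1-p)\,|r(\bot_i)-1|=|\E[(r-1)H]|\le p\gamma ,
\]
so the outcome $\bot_i$ also contributes at most $p\gamma^2$. Hence $\E(r-1)^2\le2p\gamma^2$.

By Taylor's theorem,
\[
r^{-a}\le1-a(r-1)+\tfrac12a(a+1)e^{(a+2)\eps_i}(r-1)^2\le1-a(r-1)+\tfrac34e^{1/2}a^2(r-1)^2 .
\]
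Therefore $\E r^{-a}\le1+3a^2\eps_i^2p$.

Let $\kappa=6a^2\eps_i^2\le3/8$. Then $1-e^{-\kappa}\ge0.8\kappa$, and $r^{-a}\ge e^{-1/4}\ge0.75$. So
\[
\E\big[r^{-a}e^{-\kappa H}\big]=\E r^{-a}-(1-e^{-\kappa})\,\E[r^{-a}H]\le1+\tfrac12\kappa p-0.6\,\kappa p\le1 .
\]

Let $Z=\sum_i\ln(1/r_i)$ be the log-likelihood ratio of the whole transcript. Applying the last inequality call by call gives
\[
\E\exp\Big(aZ-6a^2\sum_{i\text{ is a hit}}\eps_i^2\Big)\le1 .
\]
By assumption $6a^2\sum_{\text{hits}}\eps_i^2\le\ln(1/\delta)$, so $\E e^{aZ}\le1/\delta$. Markov's inequality gives $\Pr_D[Z>\eps]\le e^{-a\eps}/\delta=\delta$, which implies $(\eps,\delta)$-DP.
\end{proof}

\section{Analysis of the Surrogate Mechanism}\label{sec:upper}

In this section we prove Theorem~\ref{thm:upper}. In Algorithm~\ref{algo:main}, the choice of $c$ and all ties are resolved by a fixed order on $\calX^n$. Likelihoods are densities with respect to $\sum_{x\in\calX^n}\calA(x)$.

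The \emph{progress} of a step is the decrease it causes in $\ln|V|$.

\begin{lemma}[Progress]\label{lem:progress}
In every execution, $V$ stays nonempty and the total progress is at most $nd\ln2$. Moreover:
\begin{enumerate}
\item A hit has progress at least $\ln2$. A hit at level $j\ge1$ has progress at least $\ell_j/2$.
\item A test at level $j<J$ has progress at least $e^{-\ell_j}$, whatever its outcome.
\item There are at most $nd$ hits, $k$ misses and $4nd$ sampling steps.
\end{enumerate}
\end{lemma}

\begin{proof}
By the choice of $c$, we have $|V_j|\le|V_0|\le|V|/2$. So a miss keeps at least half of $V$. A hit keeps $V_j$, which is nonempty when a test is run. A sampling step requires $|V|\ge3$, and so leaves $V$ nonempty. Initially $|V|=2^{nd}$, which bounds the total progress.

If $j\ge1$, the choice of $j$ gives $|V_j|\le e^{-\ell_{j-1}}|V|=e^{-\ell_j/2}|V|$. This proves the first item. If $j<J$, a miss removes more than an $e^{-\ell_j}$ fraction of $V$, and a hit has progress at least $\ln2\ge e^{-\ell_j}$. This proves the second item. Finally, each miss ends a round, and each sampling step has progress at least $\ln(4/3)>1/4$.
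\end{proof}

\begin{lemma}[Accuracy]\label{lem:acc}
Algorithm~\ref{algo:main} $(\alpha,\beta)$-simulates $k$ $\eta$-DP algorithms.
\end{lemma}

\begin{proof}
Call a test \emph{faulty} if its noise has absolute value at least $\Delta/2$. Call a sampling step faulty if it removes $D$ from $V$.

Suppose no step is faulty. A hit at level $j$ implies $\rho(D,c)>\alpha/2+j\Delta$, and a miss implies $\rho(D,c)<\alpha/2+(j+1)\Delta$. So $D\in V$ throughout. When $\calA(c)$ is published, either the test was a miss or $V_j=\emptyset$. In both cases $\rho(D,c)\le\alpha/2+(J+1)\Delta=\alpha$. It remains to bound the probability of a fault.

\medskip\noindent\textbf{Tests.} Given the past, a test at level $j$ is faulty with probability $e^{-2\ell_j}$. By Lemma~\ref{lem:progress}, in every execution these probabilities sum to at most $nd\,e^{-\ell_0}$ over the tests with $j<J$. Over the tests with $j=J$ they sum to at most $(nd+k)e^{-2\ell_J}\le(nd+1)e^{-\ell_0}$, because $\ell_J\ge\max\{\ell_0,\ln k\}$.

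\medskip\noindent\textbf{Sampling steps.} Suppose $D\in V$ before the step. Call $x\in V$ \emph{far} if $\rho(x,D)>\alpha/2$. Since $D$ did not qualify as a surrogate, more than $|V|/2$ datasets are far. Let $\mathcal L_x$ be the likelihood of the $s$ outputs under $x$. For far $x$,
\[
\Pr[\mathcal L_x\ge\mathcal L_D]\le\E\sqrt{\mathcal L_x/\mathcal L_D}\le(1-\alpha^2/4)^{s/2}\le e^{-\ell_0}.
\]
If $D$ is removed, then fewer than $|V|/4$ other datasets are removed. So more than $|V|/4$ far datasets are kept, and each of them has $\mathcal L_x\ge\mathcal L_D$. By Markov's inequality this has probability at most $4e^{-\ell_0}$. Over all sampling steps the sum is at most $16nd\,e^{-\ell_0}$.

\medskip
The probability of any fault is at most the expected sum of the conditional fault probabilities. This is at most $19nd\,e^{-\ell_0}\le\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
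Put $\lambda=\ln(nd/\beta)\ge1$ and $\Gamma=\sqrt{nd\ln k\ln(1/\delta)}$. The hypothesis is $\eta/\alpha\le\eps/(C\lambda^2\Gamma)$.

If $\ln k\ln(1/\delta)>nd$, then $\alpha\ge\eta n$. In this case the mechanism publishes $\calA_i(D_0)$ for a fixed dataset $D_0$, which is accurate and does not access $D$.

Otherwise we run Algorithm~\ref{algo:main}, and it remains to prove privacy. In this case $\Gamma\ge\ln k\ln(1/\delta)$ and $\ln k\le nd$. Hence
\[
\ell_0=O(\lambda),\qquad J+1=O(\lambda),\qquad\ell_J\le\ell_0+2\ln k=O(\lambda\ln k).
\]

The algorithm accesses $D$ only through tests and sampled outputs, and everything else is a function of their results. The map $D\mapsto\rho(D,c)$ changes by at most $\eta$ between neighbors. So a test at level $j$ is $\eps_{(j)}$-DP, where
\[
\eps_{(j)}=4\ell_j\eta/\Delta=8(J+1)\ell_j\,\eta/\alpha .
\]
We take ``miss'' as its prior. Each sampled output is an $\eta$-DP call. We give it a prior that never occurs, so it is always charged.

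Every call has privacy parameter at most
\[
\eps_{(J)}=O(\lambda^2\ln k\cdot\eta/\alpha)=O\Big(\frac{\eps}{C\ln(1/\delta)}\Big).
\]
By Lemma~\ref{lem:progress}, a test that is a hit at level $j$ with progress $g$ satisfies $\ell_j^2\le2(\ell_0^2+\ell_J)\,g$. So in every execution the total charge is at most
\[
64(J+1)^2\frac{\eta^2}{\alpha^2}\cdot2(\ell_0^2+\ell_J)\,nd\;+\;4nd\cdot s\eta^2
=O\Big(\lambda^4\frac{\eta^2}{\alpha^2}\,nd\ln k\Big)=O\Big(\frac{\eps^2}{C^2\ln(1/\delta)}\Big).
\]
For a large enough constant $C$, Lemma~\ref{lem:tct} applies.
\end{proof}

\section{The Lower Bound}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}. Throughout, $\lambda=\ln(nd)\ge1$. The constant $C$ of the theorem is taken large compared with all other constants.

\subsection{A code over the reals}

\begin{lemma}[The matrix]\label{lem:matrix}
There are a constant $\kappa\in(0,1)$ and an integer $u_0\ge\max\{400,4/\kappa^2\}$ with the following property. For every $u\ge u_0$ and $m=\lfloor\kappa u\rfloor$, there is a matrix $Q\in\{\pm1\}^{u\times m}$ such that
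\begin{enumerate}
\item all singular values of $Q$ lie in $[\sqrt u/2,\,2\sqrt u]$, and
\item every submatrix formed by at most $m$ rows of $Q$ has norm at most $\sqrt u/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\kappa$ so that $(1+C_0)\sqrt\kappa\le1/8$ and $\kappa\ln(e/\kappa)\le c_0/128$. Take $Q$ uniformly at random. Apply Lemma~\ref{lem:ver} with $\xi=\sqrt u/8$ to $Q$, and to each of its $\binom um\le(e/\kappa)^{\kappa u}$ submatrices with $m$ rows. Both properties hold except with probability $4e^{-c_0u/128}$, which is less than $1$ for large $u$.
\end{proof}

Fix such a $Q$, and put
\[
R=Q(Q^\T Q)^{-1},\qquad\Pi=RQ^\T,\qquad L=3\sqrt\lambda .
\]
Then $Q^\T R=I$ and $\|R\|\le2/\sqrt u$, and $\Pi$ is the orthogonal projection onto the column space of $Q$. Call $y\in\R^u$ \emph{valid} if $\|(I-\Pi)y\|_\infty\le L$. For $a\in[m]$, let $\phi_a(y)$ be the number $(Q^\T y)_a/(3L)$ truncated to the interval $[-m/2,m/2]$.

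\begin{lemma}[Lipschitz on valid vectors]\label{lem:valid}
If $y,y'$ are valid and differ in at most $w$ entries, then $|\phi_a(y)-\phi_a(y')|\le w$.
\end{lemma}

\begin{proof}
If $w>m$, this follows from the truncation. Otherwise let $v=y-y'$. By the second property of $Q$,
\[
\|\Pi v\|\le\|R\|\,\|Q^\T v\|\le\|v\|/2 .
\]
Validity gives $\|(I-\Pi)v\|_\infty\le2L$. Hence
\[
\|v\|^2=\|\Pi v\|^2+\langle v,(I-\Pi)v\rangle\le\|v\|^2/4+2L\|v\|_1 ,
\]
so $\|v\|^2\le3L\|v\|_1$. By Cauchy--Schwarz, $\|v\|_1^2\le w\|v\|^2\le3Lw\|v\|_1$, that is, $\|v\|_1\le3Lw$. The entries of $Q$ are $\pm1$, so $|(Q^\T v)_a|\le3Lw$. Truncation does not increase distances.
\end{proof}

\subsection{The queries}

We split the dataset into $r$ \emph{groups}. Each group has $u$ \emph{blocks}, and each block has $t$ records and stores $b$ numbers. The parameters are
\begin{gather*}
t=\min\left\{\left\lfloor\frac{\ln(1/\delta)}{2\eps}\right\rfloor,\left\lfloor\frac n{u_0}\right\rfloor\right\},\qquad
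r=\min\left\{\left\lfloor\log_2\frac k{nd}\right\rfloor,\left\lfloor\frac n{u_0t}\right\rfloor\right\},\\
u=\left\lfloor\frac n{rt}\right\rfloor,\qquad m=\lfloor\kappa u\rfloor,\qquad b=\left\lfloor\frac{td}{20\lambda}\right\rfloor .
\end{gather*}
The hypotheses of the theorem give
\begin{equation}\label{eq:params}
t\ge\lambda,\quad r\ge1,\quad u\ge u_0,\quad \frac n2\le rtu\le n,\quad m\ge\frac{\kappa u}2,\quad b\ge\frac{td}{40\lambda},\quad rub\le nd .
\end{equation}

Let $\calG$ be the set of multiples of $1/n$ in $[-nd,nd]$. Then $|\calG|\le(nd)^3$, so $|\calG|^b\le2^{td/4}$. A Hamming ball of radius $t/2$ in $\calX^t$ has at most $2^t2^{td/2}\le2^{3td/4}$ elements. Choosing codewords greedily therefore gives a map $\mathrm{Enc}:\calG^b\to\calX^t$ under which distinct inputs differ in more than $t/2$ records.

An \emph{array} is a tuple $X=(X^1,\dots,X^r)$ of matrices $X^p\in\calG^{u\times b}$. Its dataset $D(X)$ is obtained by applying $\mathrm{Enc}$ to each of the $ru$ rows, and setting any leftover records to zero. An array is \emph{valid} if all $rb$ of its columns are valid. For $\zeta\in\{\pm1\}^r$, $a\in[m]$ and $j\in[b]$, define on valid arrays
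\[
F_{\zeta,a,j}(D(X))=\frac t2\sum_{p=1}^r\zeta_p\,\phi_a(X^p_{\cdot j}),
\]
where $X^p_{\cdot j}$ is column $j$ of $X^p$.

Suppose two valid arrays differ in $w$ rows in total. By Lemma~\ref{lem:valid}, their values of $F_{\zeta,a,j}$ differ by at most $tw/2$. Their datasets differ in at least $tw/2$ records. So Lemma~\ref{lem:ext} extends $F_{\zeta,a,j}$ to a Lipschitz function on $\calX^n$. These extensions are our queries. There are $2^rmb\le k$ of them, and we pad the list by repetition.

\subsection{The hard distribution}

Put
\[
z=\sqrt{2t\eps+2\lambda},\qquad\sigma=\min\left\{Lm,\ \frac{\sqrt{mb}}{50z}\right\},\qquad E=\frac{rt\sigma}{24000L}.
\]
We claim that $\sigma\ge\sqrt u\ge20$. First, $Lm\ge\kappa u/2\ge\sqrt u$. Second, \eqref{eq:params} gives $z^2\le4t$, so $b/z^2\ge d/(160\lambda)$. This exceeds $5000/\kappa$ when $C$ is large, and then $\sqrt{mb}/(50z)\ge\sqrt u$. We may therefore define $\tau=\sqrt{\sigma^2-u}$.

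For each $p\in[r]$, let $\Theta^p\in\R^{m\times b}$ and $G^p\in\R^{u\times b}$ have independent standard normal entries. Set
\[
Y^p=\tau R\,\Theta^p+G^p,\qquad W^p=Q^\T Y^p=\tau\Theta^p+Q^\T G^p .
\]
Every entry of $W^p$ has distribution $N(0,\sigma^2)$. Let $X$ be the array obtained by rounding each entry of each $Y^p$ to the nearest point of $\calG$. The input to the mechanism is $D(X)$.

\begin{lemma}[The array is usually valid]\label{lem:good}
With probability at least $0.99$, the array $X$ is valid and all entries of $Q^\T X^p-W^p$, for all $p$, are at most $1/2$ in absolute value.
\end{lemma}

\begin{proof}
Each entry of $(I-\Pi)Y^p=(I-\Pi)G^p$ is a centered normal variable of variance at most $1$. It exceeds $L-\frac12\ge2.5\sqrt\lambda$ in absolute value with probability at most $2(nd)^{-3}$.

Each entry of $Y^p$ is a centered normal variable of variance at most $4\tau^2/u+1\le4\sigma^2/u\le36\lambda n$. It exceeds $nd$ in absolute value with probability at most $2\exp(-nd^2/(72\lambda))\le2(nd)^{-3}$.

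There are $rub\le nd$ entries of each kind. So with probability at least $1-4(nd)^{-2}\ge0.99$, none of these events occurs. In that case rounding changes each column by at most $u/(2n)\le1/2$ in $\ell_1$ norm, and hence also in $\ell_2$ norm. Both claims follow.
\end{proof}

Assume, for contradiction, that some $(\eps,\delta)$-DP mechanism answers all queries to within $E$ with probability at least $0.95$ on every dataset. Let $A_{\zeta,a,j}$ be its answers on $D(X)$. For each $(a,j)$, choose $\hat\phi^{a,j}\in\R^r$ to minimize
\[
\max_\zeta\Big|A_{\zeta,a,j}-\tfrac t2\langle\zeta,\hat\phi^{a,j}\rangle\Big| .
\]
Let $S^p\in\{\pm1\}^{m\times b}$ have entries $S^p_{aj}=\mathrm{sign}(\hat\phi^{a,j}_p)$, where $\mathrm{sign}(0)=1$. These matrices are functions of the mechanism's output. We bound their correlation with the $W^p$ from both sides.

\subsection{Accuracy forces correlation}

\begin{lemma}\label{lem:corrlow}
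$\displaystyle\sum_{p=1}^r\E\langle S^p,W^p\rangle\ \ge\ 0.1\,\sigma\,rmb$.
\end{lemma}

\begin{proof}
Suppose the event of Lemma~\ref{lem:good} holds and all answers are within $E$. This fails with probability at most $0.06$.

Fix $(a,j)$, and write $\phi\in\R^r$ for the vector with entries $\phi_p=\phi_a(X^p_{\cdot j})$. The vector $\phi$ achieves value at most $E$ in the minimization that defines $\hat\phi=\hat\phi^{a,j}$. Hence
\[
\|\hat\phi-\phi\|_1=\max_\zeta\langle\zeta,\hat\phi-\phi\rangle\le4E/t .
\]

Suppose $|W^p_{aj}|\ge\sigma/20$. Since $\sigma\ge20$, the entry $(Q^\T X^p)_{aj}$ has the same sign as $W^p_{aj}$ and absolute value at least $\sigma/40$. Since $\sigma\le Lm$, it follows that $\phi_p$ has this sign too, and $|\phi_p|\ge\sigma/(120L)$. If $S^p_{aj}$ has the opposite sign, then $|\hat\phi_p-\phi_p|\ge\sigma/(120L)$. This can happen for at most $480LE/(t\sigma)=0.02\,r$ values of $p$.

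Now draw $(p,a,j)$ uniformly at random, and abbreviate $S=S^p_{aj}$ and $W=W^p_{aj}$. We have $W\sim N(0,\sigma^2)$, so $\Pr[|W|<\sigma/20]\le0.04$. Altogether
\[
\Pr[S\ne\mathrm{sign}(W)]\le0.06+0.04+0.02=0.12 .
\]
By Cauchy--Schwarz,
\[
\E[SW]=\E|W|-2\,\E\big[|W|\,\mathbf 1\{S\ne\mathrm{sign}(W)\}\big]\ge\sigma\big(\sqrt{2/\pi}-2\sqrt{0.12}\big)\ge0.1\,\sigma .\qedhere
\]
\end{proof}

\subsection{Privacy limits correlation}

\begin{lemma}\label{lem:corrup}
For every $p\in[r]$, \ $\E\langle S^p,W^p\rangle\le4z\sigma^2\sqrt{mb}$.
\end{lemma}

\begin{proof}
We drop the superscript $p$. For a column $y=\tau R\theta+g$ of $Y$, both $\theta$ and $\tau R^\T g$ have cross-covariance $\tau R^\T$ with $y$. All variables are jointly normal, and different columns are independent. So the centered matrix $\Theta-\tau R^\T G$ is independent of $(Y^1,\dots,Y^r)$, and hence of $S$. It follows that $\E\langle S,\Theta\rangle=\tau\,\E\langle RS,G\rangle$, and therefore
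\[
\E\langle S,W\rangle=\E\langle U,G\rangle=\sum_{i=1}^u\E\langle U_i,G_i\rangle,\qquad\text{where }U=(\tau^2R+Q)S .
\]
We have $\|\tau^2R+Q\|\le2\tau^2/\sqrt u+2\sqrt u=2\sigma^2/\sqrt u$. So in every execution
\[
\|U\|_F\le\nu:=2\sigma^2\sqrt{mb/u}.
\]

Fix $i$, and let $O_i$ be the event $\langle U_i,G_i\rangle>z\|U_i\|$. Consider a second experiment, in which the dataset is built with an independent copy $G_i'$ in place of $G_i$, while $O_i$ still refers to $G_i$. There $U$ is independent of $G_i$, so $O_i$ has probability at most $e^{-z^2/2}$.

Conditioned on all the normal variables, the datasets of the two experiments differ in at most $t$ records, and $O_i$ is a fixed set of outputs of the mechanism. Apply \eqref{eq:group} and average. Using $t\eps\le\frac12\ln(1/\delta)$ and $\delta\le(nd)^{-4}$, we find that in the original experiment
\[
\Pr[O_i]\le e^{t\eps-z^2/2}+te^{t\eps}\delta\le\frac1{nd}+n\sqrt\delta\le\frac2{nd}.
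\]
Since $\E\|G_i\|^2=b$, Cauchy--Schwarz gives
\[
\E\langle U_i,G_i\rangle\le z\,\E\|U_i\|+\nu\,\E\big[\|G_i\|\,\mathbf 1_{O_i}\big]\le z\,\E\|U_i\|+\nu\sqrt{2b/(nd)} .
\]
Now sum over $i$, using $\sum_i\|U_i\|\le\sqrt u\,\nu$, $ub\le nd$ and $z\ge\sqrt2$:
\[
\E\langle S,W\rangle\le(z+\sqrt2)\sqrt u\,\nu\le4z\sigma^2\sqrt{mb}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

\begin{proof}
Lemmas~\ref{lem:corrlow} and~\ref{lem:corrup} give $\sigma\ge\sqrt{mb}/(40z)$, which contradicts the choice of $\sigma$. So every $(\eps,\delta)$-DP mechanism has error greater than $E$ with probability greater than $1/20$ on some dataset.

It remains to evaluate $E$. By \eqref{eq:params},
\[
E=\Omega\left(\min\left\{rtm,\ \frac{rt\sqrt{mb}}{zL}\right\}\right)=\Omega\left(\min\left\{n,\ \frac{t\sqrt{rnd}}{z\lambda}\right\}\right).
\]

Suppose first that $t$ and $r$ both equal the first terms in their definitions. Then $t\eps\ge\frac14\ln(1/\delta)\ge\lambda$, so $z^2\le4t\eps$. Also $r\ge\frac12\log_2(k/nd)$. Hence
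\[
\frac{t\sqrt{rnd}}{z\lambda}\ge\frac{\sqrt{rtnd/\eps}}{2\lambda}=\Omega\left(\frac{\sqrt{nd\,\ln(k/nd)\,\ln(1/\delta)}}{\eps\lambda}\right).
\]

Otherwise $rt\ge n/(2u_0)$. Since $z^2\le4t$ and $d\ge\lambda^2$,
\[
\frac{t\sqrt{rnd}}{z\lambda}\ge\frac{\sqrt{rtnd}}{2\lambda}=\Omega(n).
\]
In both cases $E$ is at least the bound stated in the theorem, for a suitable constant $c$.
\end{proof}

\section{From Simulation to Lipschitz Queries}\label{sec:cor}

\begin{lemma}\label{lem:lap}
A mechanism that $(\alpha,\beta)$-simulates $k$ $\eta$-DP algorithms, with $\alpha\le1/4$, can be used to answer $k$ adaptive Lipschitz queries to within $4\alpha/\eta$. The failure probability and the privacy parameters are unchanged.
\end{lemma}

\begin{proof}
Given $f$, submit the $\eta$-DP algorithm $D\mapsto f(D)+\Lap(1/\eta)$, and answer with a median $\hat a$ of the published distribution. Suppose that distribution is $\alpha$-accurate. Then $f(D)+\Lap(1/\eta)$ falls on each side of $\hat a$ with probability at least $1/2-\alpha$. This means $\frac12e^{-\eta|\hat a-f(D)|}\ge\frac12-\alpha$, so
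\[
\eta\,|\hat a-f(D)|\le\ln\frac1{1-2\alpha}\le4\alpha .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If $\Phi=n$, both upper bounds follow by answering from a fixed dataset. Otherwise, the upper bound in the second item is Theorem~\ref{thm:upper}. For the upper bound in the first item, take $\alpha=1/4$ and the largest $\eta$ that Theorem~\ref{thm:upper} allows, and apply Lemma~\ref{lem:lap}.

For $k\ge2nd$ we have $\ln k\le3\ln(nd)\ln(k/nd)$. So Theorem~\ref{thm:lower} gives the lower bound in the first item. By Lemma~\ref{lem:lap}, this implies the lower bound in the second item.
\end{proof}

\end{document}
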